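\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathcal T}\newcommand{\W}{\mathcal W_\chi}\newcommand{\A}{\mathcal A}
\newcommand{\cc}{\mathfrak c}\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Rea}{Re}\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\en}{en}\DeclareMathOperator{\ex}{ex}

\title[Counting Cusp Forms with Unitary Twists]{Counting Cusp Forms on Hyperbolic Surfaces with Unitary Twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask for which finite-area hyperbolic surfaces the cusp forms, twisted by a singular unitary representation, obey Weyl's law. Among once-punctured tori and four-punctured spheres there are at most countably many such surfaces. In any Teichm\"uller space they form a countable union of points and submanifolds of positive codimension, and an analytic arc containing uncountably many of them is, on a dense open set, locally a geodesic of Thurston's metric. The proof exhibits quadratically many poles of the Eisenstein series for complex values of the deformation parameter. It needs no hypothesis on multiplicities.
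\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $S$ be a connected oriented surface of finite type with at least one puncture, whose Teichm\"uller space $\T$ has positive dimension. We fix a unitary representation $\chi$ of $\pi_1(S)$ on a finite-dimensional space $V$. We assume that $\chi$ is \emph{singular}: the monodromy around some puncture fixes a non-zero vector. The trivial representation is an example.

Doll, Fedosova and Pohl \cite{DFP} proved that the twisted Laplacian of a geometrically finite surface has $O(r^2)$ resonances of modulus at most $r$. For $X\in\T$ the total count is known asymptotically, and the question is how it splits. Let $N^{\rm cusp}(r)$ count the cusp forms with eigenvalue at most $r^2$, and let $N^{\rm scat}(r)$ count the poles of the scattering determinant in $|s|\le r$. Selberg's theory (see \cite{Venkov}) gives
\begin{equation}\label{eq:selberg}
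N^{\rm cusp}(r)+\tfrac12N^{\rm scat}(r)\sim \frac{\dim V\cdot\operatorname{area}(X)}{4\pi}\,r^2 .
\end{equation}
We write $\W$ for the set of $X\in\T$ whose cusp forms obey \emph{Weyl's law}, meaning that $N^{\rm cusp}(r)$ alone is asymptotic to the right-hand side. Outside $\W$, the count of scattering poles has the full order $r^2$ along a sequence of radii.

For trivial $\chi$, Selberg expected Weyl's law to hold always. The work of Phillips and Sarnak suggests instead that it holds only for arithmetic surfaces \cite{Sarnak}, and these form a countable set. Our first theorem confirms the countability in the Teichm\"uller spaces of lowest dimension, for every twist.

\begin{theorem}\label{thm:countable}
If $S$ is a once-punctured torus or a four-punctured sphere, then $\W$ is at most countable.
\end{theorem}

In higher dimension one obstruction remains. By an \emph{arc} we mean a real-analytic immersion $t\mapsto X_t$ of an open interval into $\T$. Let $\ell_\alpha(t)$ be the length of the closed geodesic $\alpha$, and put
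\[
\theta(t)=\sup_\alpha \dot\ell_\alpha(t)/\ell_\alpha(t).
\]
This is Thurston's asymmetric norm of $\dot X_t$, and it is positive \cite{Thurston}. Let $\A_t$ be the set of geodesics that are limits of closed geodesics $\alpha_j$ with $\theta\ell_{\alpha_j}-\dot\ell_{\alpha_j}\to0$. It is a compact geodesic lamination. We speak of a \emph{stretch arc} if $\A_t$ is independent of $t$ and has a non-closed leaf. A stretch arc is a geodesic of Thurston's metric, since one fixed lamination grows at the maximal rate throughout.

\begin{theorem}\label{thm:structure}
The set $\W$ is a countable union of points and real-analytic submanifolds of positive codimension. If an arc meets $\W$ in an uncountable set, then it lies in $\W$, and each of its subarcs contains a subarc that is a stretch arc for both orientations.
\end{theorem}

In particular, either $\W$ is countable or it contains such a two-sided stretch arc. Taking permutation representations for $\chi$ gives the following.

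\begin{cor}\label{cor:covers}
For all $X\in\T$ outside a countable union of submanifolds of positive codimension, Weyl's law for cusp forms fails on $X$ and on every finite cover of $X$. In the situation of Theorem~\ref{thm:countable} the exceptional set is countable.
\end{cor}

We expect $\W$ to be countable for every $S$, but we have not been able to exclude stretch arcs when $\dim\T>2$. Our method also does not decide the question for any individual surface.

\subsection*{Prior Results}
Colin de Verdi\`ere \cite{CdV} showed that generic compactly supported changes of the metric destroy all embedded eigenvalues. Within constant curvature, Phillips and Sarnak \cite{PS85,PS92} found a criterion for a cusp form to dissolve into a resonance, and Petridis and Risager \cite{PR} gave higher-order versions. The failure of Weyl's law, or the disappearance of cusp forms, was obtained under unproved hypotheses on multiplicities by Wolpert \cite{Wolpert}, Judge \cite{Judge} and Luo \cite{Luo}, and for character twists in \cite{PS94}. Hillairet and Judge \cite{HJ} proved unconditionally that a generic hyperbolic triangle with a cusp has no non-constant Neumann eigenfunction. Their generic triangles do not generate discrete groups.

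\subsection*{Structure}
If Weyl's law holds on an uncountable set, then it holds along an arc. We give the parameter of this arc complex values. The lengths $\ell_\alpha$ become complex, and the Eisenstein series is governed near the boundary of its sector of convergence by the geodesics that maximize $\arg\ell_\alpha$. If these are finitely many closed geodesics, they produce a two-dimensional lattice of poles. A subharmonicity argument shows that this is incompatible with Weyl's law on the real arc.

Several ingredients have classical sources. The subharmonicity argument is due to Lelong \cite{LG}, and Christiansen \cite{Chr} brought it into resonance counting. Lattices of poles generated by one hyperbolic orbit are familiar from obstacle scattering \cite{Gerard}. Our transfer operator is modelled on Mayer's \cite{Mayer}. The study of $\A_t$ adapts Thurston's theory of maximal stretch \cite{Thurston} and the sub-actions of ergodic optimization \cite{Bousch}.

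\subsection*{Outline}
Section~\ref{sec:prelim} reduces the problem to arcs. Section~\ref{sec:coding} writes the Fourier coefficients of the Eisenstein series as sums over words. Section~\ref{sec:stretch} analyzes the maximizing geodesics, and Section~\ref{sec:poles} constructs the poles. The theorems are proved in Section~\ref{sec:count}.

\section{Preliminaries}\label{sec:prelim}

\subsection*{Conventions}
The letters $c,C$ denote positive constants that may change from line to line, and $e(x)=e^{2\pi ix}$. When an arc is given, we assume that $0$ lies in its domain, and we extend analytic quantities holomorphically to a disc $\D$ around $0$. We shrink $\D$ finitely often. A holomorphic function on $\D$ is \emph{real} if it is real on $\D\cap\R$. Estimates for such functions are uniform on $\D$.

Each cusp has coordinates $x+iy$ with $x\in\R/\Z$. There, a section of the flat bundle expands into modes $e(\nu x)b$, where $b$ is an eigenvector of the monodromy with eigenvalue $e(\nu)$. The modes with $\nu=0$ form the constant term.

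\subsection{The Truncated Laplacian}
Fix a large height $Y$. Let $H$ be the space of sections whose constant terms vanish for $y>Y$, and which are of class $H^1$ except that the constant terms may jump at $y=Y$. Let $\tr f$ be the vector of constant terms at $y=Y^-$. We write $q$ for the Dirichlet form and $m$ for the $L^2$-form.

The spectrum of $q$ relative to $m$ is discrete, and its counting function is asymptotic to the right-hand side of \eqref{eq:selberg}. See \cite{LP,CdV}; the bracketing argument is not affected by the twist. An eigenfunction is a cusp form if and only if $\tr f=0$. Let $H'\subset H$ be the orthogonal complement of the cusp forms, and let $N'(r)$ count its eigenvalues up to $r^2$. Then
\[
X\in\W\iff N'(r)=o(r^2).
\]
Locally on $\T$ we can identify the surfaces by maps that are the identity in the cusp coordinates for $y\ge Y-1$, in such a way that the metrics depend analytically on the point \cite{PS85,PS92}. Then $H$ and $\tr$ are fixed, while $q$ and $m$ are analytic families of bounded forms.

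\begin{lemma}\label{lem:persist}
\begin{enumerate}
\item An arc that meets $\W$ in an uncountable set lies in $\W$.
\item $\W$ is a countable union of points and analytically embedded balls.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) It suffices to treat an arc inside one neighborhood as above. By Rellich's theorem \cite[Chapter~VII]{Kato} there is a complete system of analytic eigenbranches. Group those with the same eigenvalue function $\lambda_\iota(t)$, and let $\rho_\iota$ be the generic rank of $\tr$ on their span. Then
\begin{equation}\label{eq:branches}
N'_t(r)\le\sum_{\lambda_\iota(t)\le r^2}\rho_\iota ,
\end{equation}
and for $t$ outside a countable set equality holds for all $r$. Since $|\dot\lambda_\iota|\le C(1+\lambda_\iota)$, the right-hand side is $o(r^2)$ either for all $t$ or for none. Hence the arc lies in $\W$ as soon as equality holds at one point of $\W$.

(2) Take an interval with rational endpoints, and a rational coordinate ball in $\T$ on which these endpoints are not eigenvalues. Let $\Pi$ be the spectral projection and $A$ the truncated Laplacian. The number of eigenvalues of $H'$ in the interval is the rank of the analytic matrix $(\tr A^k\Pi)_{k<\operatorname{rank}\Pi}$. The minors of all these matrices form a countable family of analytic functions $f_i$.

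There is a countable family of embedded balls and points with this property: every $X$ lies in a member $W$ such that each $f_i$ vanishing at $X$ vanishes near $X$ on $W$. To see this, use induction on the dimension. A ball of full dimension serves for $X$ unless $X$ is a zero of some $f_i\not\equiv0$, and these zeros lie in countably many analytic hypersurfaces.

On $W$ all the ranks are constant near $X$. So equality holds in \eqref{eq:branches} at $X$ for every arc in $W$ through $X$. If $X\in\W$, it follows that $W\subset\W$.
\end{proof}

\subsection{Fourier Coefficients}
Fix a cusp, called the \emph{source}, and a vector $v\neq0$ fixed by its monodromy. Let $E(s)$ be the associated Eisenstein series. Its constant terms consist of $y^sv$ in the source and of multiples of $y^{1-s}$. By Green's formula, its truncation at height $Y$ equals $(2s-1)Y^{s-1}P(s)^{-1}\tr^*v$, where
\[
P(s)=q-s(1-s)m+\frac{s-1}{Y}\tr^*\tr .
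\]
Along an arc, $P_t(s)$ is a holomorphic Fredholm family on $\C\times\D$ that is invertible at $s=2$. For a mode $(\nu,b)$ with $\nu\ne0$ in any cusp, let $F_{\nu,b}(s,t)$ be the corresponding Fourier coefficient of $(2s-1)Y^{s-1}P_t(s)^{-1}\tr^*v$ at height $Y$. It is meromorphic on $\C\times\D$.

\section{Geometry of Ideal Triangulations}\label{sec:coding}

\subsection{Words}
Fix an ideal triangulation of $S$ and decorate the cusps with horocycles of length one. For two cusp points of the universal cover let $L(P,P')=e^{d/2}$, where $d$ is the signed distance between their horocycles \cite{Penner}.

A \emph{state} is a directed edge of the triangulation. Given a lift $(P_0,P_1)$, turn about $P_1$ through $n\ge1$ triangles, beginning with the one on the left, to reach an edge $(P_1,P_2)$. Then turn about $P_2$ through $n'\ge1$ triangles, beginning on the right, to reach $(P_2,P_3)$. This move is a \emph{letter} $a$ leading from one state to another, and we put $|a|=nn'$. A \emph{word} $w$ is a composable sequence of $\#w\ge0$ letters.

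The lifted triangulation is combinatorially the Farey triangulation, and words are continued fractions of even length. Hence:
\begin{itemize}
\item oriented geodesics between cusps correspond bijectively to words;
\item oriented closed geodesics correspond to closed words up to cyclic shift;
\item geodesics with no end in a cusp correspond to bi-infinite words.
\end{itemize}
Since there is a dense geodesic, any two states are joined by a word.

Attach to $(P_0,P_1)$ the boundary coordinate $z$ in which $P_1=\infty$ has its horocycle at height one, $P_0=0$, and the next turn moves towards negative $z$. One turn changes this coordinate by
\begin{equation}\label{eq:turn}
z\mapsto L^{-2}(z+h)^{-1},
\end{equation}
where $L=L(P_1,P_2)$ and $h\asymp n$ is the horocyclic length swept out. A vertex $Q$ with coordinate $z$ satisfies $L(Q,P_2)=L(Q,P_1)\,L\,|z+h|$. Let $g_w$ be the change of coordinate along $w$, and put $\tau_w=-\log g_w'$. The geodesic between cusps coded by $w$, with first state $e$, has
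\[
L_w^2=L_e^2\,e^{\tau_w(0)}.
\]
A closed word has length $\ell_w=\tau_w(z_w)$, where $z_w$ is the attracting fixed point of $g_w$.

Now let the surface move along an arc. For $t\in\D$ the numbers $L$ and $h$ have small arguments. So the maps \eqref{eq:turn} send a neighborhood of the closure of $\Omega=\{\Rea z>-c,\ |z|<C\}$ into a fixed compact subset of $\Omega$. Define $\tau_w$ as a sum of principal logarithms. The Schwarz lemma gives, for $z,z'\in\Omega$ and $t\in\D$,
\begin{equation}\label{eq:dist}
\begin{gathered}
|g_w'(z)|\le Ce^{-c\#w},\qquad |\tau_w(z)-\tau_w(z')|\le C|z-z'|,\\
\tau_a=2\log|a|+O(1),\qquad |\tau_w(z;t)-\tau_w(z;0)|\le C|t|\,\#w .
\end{gathered}
\end{equation}
In particular $|\ell_w(t)/\ell_w(0)-1|\le C|t|$. If the periodic repetitions of two closed words end with the same $M$ letters, then
\begin{equation}\label{eq:paste}
\ell_{ww'}=\ell_w+\ell_{w'}+O(e^{-cM}).
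\end{equation}

\subsection{Dirichlet Series}
After a lift of each state has been chosen, $\chi$ assigns to each word a unitary matrix $U_w$, with $U_{ww'}=U_{w'}U_w$. It assigns a vector $v_e\ne0$ to each state $e$ that leaves the source. If $w$ ends at the state $e'$, then its starting point has the cusp coordinate $x_{e'}\pm g_w(0)$ as seen from its endpoint. Unfolding $E(s)$ gives
\begin{equation}\label{eq:fourier}
F_{\nu,b}(s,t)=\beta_\nu(s)\sum_w L_w^{-2s}\,e\bigl(-\nu(x_{e'}\pm g_w(0))\bigr)\,(U_wv_e,b)_V .
\end{equation}
The sum runs over the words from the source to the cusp in question, and
\[
\beta_\nu(s)=2\pi^s|\nu|^{s-1/2}Y^{1/2}K_{s-1/2}(2\pi|\nu|Y)/\Gamma(s).
\]
This factor has no zeros in $\Rea s>1/2$. By \eqref{eq:dist} and analytic continuation in $t$, formula \eqref{eq:fourier} holds for all $t\in\D$ when $s$ is real and large.

\subsection{Coordinates at a Closed Geodesic}
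Let $\gamma$ be a primitive oriented closed geodesic. Choose a word $p=p_\gamma$ for it, and put $q_\gamma=e^{-\ell_\gamma}$. Let $\zeta=\kappa_\gamma(z)$ be the M\"obius coordinate in which $g_p$ is multiplication by $q_\gamma$, normalized by $\kappa_\gamma'(z_p)=1$. It is holomorphic on $\Omega$. We say that a word begins or ends \emph{at $\gamma$} if it begins or ends at the first state of $p_\gamma$. We use three kinds of words.
\begin{itemize}
\item An \emph{initial} word leads from the source to $\gamma$. We put $\zeta_w=\kappa_\gamma(g_w(0))$ and $\sigma_w=2\log L_e+\tau_w(0)-\log\kappa_\gamma'(g_w(0))$.
\item A \emph{connecting} word leads from $\gamma$ to $\gamma'$. We put $\tilde g_w=\kappa_{\gamma'}g_w\kappa_\gamma^{-1}$, $\zeta_w=\tilde g_w(0)$ and $\sigma_w(\zeta)=\tau_w(z)+\log\kappa_\gamma'(z)-\log\kappa_{\gamma'}'(g_w(z))$.
\item A \emph{final} word leads from $\gamma$ to any state. We put $\sigma_w(\zeta)=\tau_w(z)+\log\kappa_\gamma'(z)$.
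\end{itemize}
In the last two cases $e^{-\sigma_w(\zeta)}$ is the derivative of a M\"obius map, so
\[
\sigma_w(\zeta)=\sigma_w+2\log(1-b_w\zeta),\qquad \sigma_w:=\sigma_w(0),\quad |b_w|\le C.
\]
The powers of $p_\gamma$, regarded as connecting $\gamma$ to itself, are called \emph{trivial}. For all other words, $\zeta_w$ and $b_w$ are non-zero at real $t$ whenever they are defined, because distinct codes have distinct endpoints. If $u$ ends and $u'$ begins at $\gamma$, then
\begin{equation}\label{eq:wind}
\sigma_{up^nu'}=\sigma_u+n\ell_\gamma+\sigma_{u'}+2\log(1-q_\gamma^n\zeta_ub_{u'}).
\end{equation}

\section{Geodesics of Maximal Stretch}\label{sec:stretch}

\subsection{The Maximizing Set}
Fix an arc, and let $\D^+\subset\D$ be a small closed half-disc around $0$ in $\Ima t\ge0$. Put $\Theta(t)=\sup_\alpha\arg\ell_\alpha(t)$. The functions $\log(\ell_\alpha/\ell_\alpha(0))$ are uniformly bounded, so $\Theta/\Ima t$ extends continuously to the real axis, where it equals $\theta$. For a real holomorphic function $f$ define
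\[
\ang{f}_t=-\frac{\Ima\bigl(e^{-i\Theta(t)}f(t)\bigr)}{\Ima t}\quad(\Ima t>0),\qquad \ang f_t=\theta(t)f(t)-\dot f(t)\quad(t\in\R).
\]
This is continuous on $\D^+$, and it satisfies $|\ang f_t|\le C\sup_\D|f|$ and $\ang1_t\ge c$. The \emph{cost} of a closed word is $\ang{\ell_w}_t\ge0$.

Let $\mathcal L_t$ be the set of words that occur in the periodic repetitions of closed words of arbitrarily small cost. Let $\A_t$ be the set of bi-infinite words, or geodesics, all of whose finite subwords lie in $\mathcal L_t$. For real $t$ this is the set of the introduction. It is invariant under reversal of orientation. We call $\A_t$ \emph{periodic} if it is a finite union of closed geodesics.

For $w=a_1\cdots a_n$ and $M\ge1$, let $D_M(w)$ be the sum of $1+\log|a_i|$ over those $i$ for which $i<M$ or $a_{i-M+1}\cdots a_i\notin\mathcal L_t$.

\begin{lemma}\label{lem:coercive}
Closed words of cost at most $1$ use only letters from a finite set that is independent of $t$. We have $|\ang{\tau_w(0)}_t|\le C$ for $w\in\mathcal L_t$. For each $t$ and $M$ there is $\eta>0$ such that all words satisfy
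\[
\ang{\tau_w(0)}_t\ge\eta D_M(w)-C.
\]
Moreover $\A_t\neq\emptyset$.
\end{lemma}

\begin{proof}
For a finite or left-infinite word $\mathbf x$, let $z_{\mathbf x}$ be the coordinate of its starting point at its last state. Put $k(\mathbf x,w)=\ang{\tau_w(z_{\mathbf x})}_t$. Closing $w$ up with a word from a fixed finite set shows that $k(\mathbf x,w)\ge-C$. So $u(\mathbf x)=\inf_wk(\mathbf x,w)$ is bounded, and the \emph{reduced cost}
\[
k(\mathbf x,a)+u(\mathbf xa)-u(\mathbf x)
\]
is non-negative and at least $c\log|a|-C$. Its sum along a word is $\ang{\tau_w(0)}_t+O(1)$, and its sum over a period is the cost. This proves the first two claims.

We show that, for suitable $K$ and $\eta_1\in(0,1)$, any segment containing $K$ of the indices counted by $D_M$ has reduced cost at least $\eta_1$. Otherwise its letters lie in a finite set. Given $M'\ge M$, if $K$ is large then two of these indices are preceded by the same $M'$ letters. The word between them is closed and has cost at most $\eta_1+Ce^{-cM'}$. Its repetition contains one of finitely many words of length $M$ outside $\mathcal L_t$. This is impossible if $\eta_1$ is small and $M'$ is large.

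Cutting $w$ into such segments, and using also the lower bound $c\log|a|-C$, we obtain the inequality. If $\A_t$ were empty, it would give $\ang{\ell_w}_t\ge c\,\ell_w(0)$ for all closed words, contrary to the definitions of $\Theta$ and $\theta$.
\end{proof}

\begin{lemma}\label{lem:nocross}
For every $M$, if $\Ima t$ is small enough, no two geodesics of $\A_t$ intersect transversally while crossing at most $M$ edges together. In particular, $\A_t$ is a lamination for real $t$.
\end{lemma}

\begin{proof}
Otherwise there are $t_j\to t_*\in\R$ and hyperbolic elements $\alpha_j,\beta_j$ whose costs at $t_j$ tend to $0$ and whose axes cross at angles bounded away from $0$ and $\pi$. Passing to powers, we may assume that their lengths tend to infinity. By the trace identity, the functions
\[
x_j^\pm=\frac{\cosh(\ell_{\alpha_j\beta_j^{\pm1}}/2)}{2\cosh(\ell_{\alpha_j}/2)\cosh(\ell_{\beta_j}/2)}
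\]
satisfy $x_j^++x_j^-=1$. They omit the values $0$ and $1$ on $\D$, and the numbers $x_j^\pm(t_*)$ stay in a compact subset of $(0,1)$. By Montel's theorem we may assume that $x_j^\pm\to x^\pm$ locally uniformly. Since
\[
2\log x_j^\pm=\ell_{\alpha_j\beta_j^{\pm1}}-\ell_{\alpha_j}-\ell_{\beta_j}+o(1),
\]
we get $\ang{\log x^\pm}_{t_*}\ge0$. This says that $\dot x^\pm\le\theta x^\pm\log x^\pm<0$ at $t_*$, which contradicts $\dot x^++\dot x^-=0$.
\end{proof}

A \emph{path} is a finite sequence of consecutive edge crossings. Let $p_t(n)$ be the number of paths with $n$ crossings that occur in $\A_t$. Each has one or two continuations on either side, and $s_t(n)=p_t(n+1)-p_t(n)$ counts those with two forward continuations. A path with two continuations on both sides is \emph{bispecial}. The difference $s_t(n+1)-s_t(n)$ is the sum, over the bispecial paths with $n$ crossings, of the number of two-sided continuations minus $3$ \cite{Cassaigne}. If all four continuations occur, two geodesics of $\A_t$ cross. Hence $s_t$ is non-increasing for real $t$, and it is non-increasing up to any prescribed length if $\Ima t$ is small.

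\begin{lemma}\label{lem:usc}
Let $\D^+$ be small enough. If $t_j\to t$ in $\D^+$ and $u\in\mathcal L_{t_j}$ for all $j$, then $u\in\mathcal L_t$. In particular, the set of $t$ for which $\A_t$ is periodic is open in $\D^+$.
\end{lemma}

\begin{proof}
For any fixed $n$ we have $p_t(n)\le Cn$ on a small half-disc, with $C$ independent of $n$. By submultiplicativity, we can therefore arrange that each $\mathcal L_t$ has at most $Ce^{cM/2}$ words of length $M$, where $c$ is the constant in \eqref{eq:paste}.

Fix $M\ge\#u$. Choose a closed word containing $u$ whose cost at $t_j$ is less than $e^{-M}$ and whose subwords of length $M$ all lie in $\mathcal L_{t_j}$. Start at a block of length $M$ containing $u$, stop at the first return to this block, and erase loops between equal blocks by always jumping to the last occurrence. There are at most $Ce^{cM/2}$ erasures, and each erased loop has non-negative cost. By \eqref{eq:paste} we obtain a closed word containing $u$, with at most $Ce^{cM/2}$ letters, of cost at most $e^{-M}+Ce^{-cM/2}$.

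Only finitely many words arise in this way, so one of them satisfies the same bound at $t$. Now let $M\to\infty$.
\end{proof}

\begin{prop}\label{prop:constant}
Every arc has a subarc on which $\A_t$ is constant.
\end{prop}

\begin{proof}
Choose a real $t$ and an $n$ that minimize $s_t(n)$, with minimum $s_*$. Keeping $n$ and $s_t(n)=s_*$, choose $t$ to minimize $p_t(n+1)$. By Lemma~\ref{lem:usc}, there is an interval $J\ni t$ on which the paths with $n+1$ crossings form a subset of those at $t$. By minimality they form the same set.

Monotonicity gives $s_{t'}(n')=s_*$ for all $n'\ge n$ and $t'\in J$. So $p_{t'}(n')$ is independent of $t'\in J$ for every $n'>n$. By Lemma~\ref{lem:usc} the set of paths with $n'$ crossings is then locally constant on $J$, and hence constant.
\end{proof}

\subsection{The Once-Punctured Torus}
On the torus we can reach a periodic set even from a stretch arc. The reason is that for complex $t$ the preference against crossings is reversed at large scales.

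\begin{prop}\label{prop:torus}
Let $S$ be a once-punctured torus, and suppose that $\A_t=\Lambda$ for all real $t\in\D^+$. Then $\A_t$ is periodic for some $t\in\D^+$.
\end{prop}

\begin{proof}
Suppose not. Closed geodesics of small cost stay close to $\Lambda$ and approximate each of its leaves, so $\Lambda$ is chain recurrent. A compact chain recurrent lamination of the punctured torus is a closed geodesic, a minimal lamination of irrational slope, or a closed geodesic together with one spiralling leaf \cite{DLRT}. We treat the last two cases. We consider one of the two orientations of $\Lambda$, and we put $\theta=\theta(0)$.

\smallskip
\emph{Irrational slope.} Suppose that two geodesics of $\A_t$ share a long path $w$ and separate at both of its ends. Let $z,z'$ be the coordinates of their backward endpoints at the first state in $w$, and let $f,f'$ be those of their forward endpoints. Approximate the geodesics by long closed words $\alpha,\beta$ of small cost that begin at this state. Then
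\[
\ell_{\alpha\beta}-\ell_\alpha-\ell_\beta\to2\log\frac{(z-f')(z'-f)}{(z-f)(z'-f')}=\mp e^{-\mathsf R}.
\]
The minus sign occurs exactly when the geodesics cross. The cross ratio differs from $1$ by $\pm(z-z')(f-f')/\bigl((z-f)(z'-f')\bigr)$. By \eqref{eq:dist} and the finiteness of the alphabet, $\mathsf R$ is therefore a real holomorphic function equal to $\tau_w+O(1)$, where $\tau_w$ refers to the letters contained in $w$.

Since $\alpha\beta$ has non-negative cost, $\ang{\mp e^{-\mathsf R}}_t\ge0$. For $\Ima t>0$ this reads $\mp\sin(\Ima\mathsf R+\Theta)\ge0$. Let $w$ be a path of $\Lambda$, of length $R$ on $X_0$, and let $t=i\varepsilon$ with $\theta\varepsilon R\le2\pi$. Lemma~\ref{lem:coercive} gives $\dot\tau_w(0)=\theta R+O(1)$, so $\Ima\mathsf R+\Theta=\theta\varepsilon(R+O(1))$. Consequently:
\begin{enumerate}
\item[(a)] if $C<R<\pi/(\theta\varepsilon)-C$, the two geodesics do not cross;
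\item[(b)] if $\pi/(\theta\varepsilon)+C<R<2\pi/(\theta\varepsilon)-C$, they do cross.
\end{enumerate}

The paths of $\Lambda$ form a Sturmian system \cite[Chapter~2]{Lothaire}. At every large scale, the graph of overlapping paths has two independent cycles. Let $w_1,w_2,\dots$ be the long bispecial paths, with lengths $R_i$. Then $R_{i+1}-R_i\to\infty$. At the scale of $w_i$ the graph is a figure eight with loops $A$ and $B$. The transitions $AB$ and $BA$ occur in $\Lambda$, so they do not cross, whereas $AA$ and $BB$ cross.

Every path of $\A_t$ lies on a cycle of its own graph. Thus, whenever the graph of $\A_t$ is contained in that of $\Lambda$, the two are equal, for otherwise $\A_t$ would be periodic. For the same reason, $\A_t$ must then use $AB$, $BA$, and at least one of $AA$ and $BB$.

Take $j$ large and define $\varepsilon$ by $\pi/(\theta\varepsilon)=(R_{j-1}+R_j)/2$. We claim that for all $t\in[0,i\varepsilon]$ the graph of $\A_t$ equals that of $\Lambda$ up to the scale of $w_j$. Up to any fixed scale this follows from Lemma~\ref{lem:usc}. Between bispecial scales the graph is determined by the preceding one. At $w_i$ with $i<j$, statement (a) shows that exactly one of $AA$ and $BB$ occurs. Each alternative is closed in $t$ by Lemma~\ref{lem:usc}, so the alternative is the same as at $t=0$. This proves the claim. At $t=i\varepsilon$ the path $w_j$ is therefore continued by both $AB$ and $BA$, which contradicts (b).

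\smallskip
\emph{A spiralling leaf.} Here $\Lambda$ consists of $p^\infty$ and $p^\infty up^\infty$. Write $\ell=\ell_p$ and $q=e^{-\ell}$. Fix a large $n_0$ and put $\delta=\sup_\D|q|^{n_0}$. By Lemma~\ref{lem:usc}, for small $t$ every closed word of sufficiently small cost is a power of $p$ or has the form $w=p^{n_1}u\cdots p^{n_r}u$ with all $n_i\ge n_0$. As in \eqref{eq:wind},
\[
\ell_w=\sum_i\bigl(n_i\ell+\sigma_u+2\log(1-q^{n_i}\zeta_ib_u)\bigr).
\]
Here $\zeta_i=\zeta_u+O(\delta)$, and the $k$-th preceding exponent affects $\zeta_i$ only by $O((C\delta)^k)$. For real $t$ both leaves lie in $\A_t$, so $\ang\ell_t=\ang{\sigma_u}_t=0$. Hence $\sigma_u=c_0\ell$ with a real constant $c_0$, and
\[
\ell_w/\ell=\sum_i(n_i+c_0+E_i),\qquad E_i=\exp\bigl(-n_i\ell+h+O(\delta)\bigr),
\]
where $h$ and the error are real holomorphic functions. The sign of $E_i$ is positive because $p^nu$ has non-negative cost for real $t$.

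Choose $\omega\in[\frac14,\frac34]$ such that $j\mapsto e^{-j\ell(0)}(j+\omega)$ has a unique maximum on $j\ge0$, attained at $j_0$. For large $m$ choose $t=i\varepsilon$ with $(m-\omega)\Ima\ell-\Ima h=\pi$, and put $K=|e^{-m\ell+h}|\Ima\ell$. The argument of $E_i$ is $-\pi-(n_i-m+\omega+O(\delta))\Ima\ell$. For $n_i<m$ this gives $\Ima E_i\le-cK$. For $n_i=m+j$ with $j\ge0$ it gives $\Ima E_i\le CK|q|^j(j+1)$, and for bounded $j$
\[
\Ima E_i=K\bigl(e^{-j\ell(0)}(j+\omega)+O(\delta)+o(1)\bigr)\qquad(m\to\infty).
\]
Let $\alpha=p^{m+j_0}u$, and let $\varphi>0$ be the argument of $\ell_\alpha/\ell$. Consider
\[
\sum_i\bigl(\tan\varphi\,\Rea(n_i+c_0+E_i)-\Ima E_i\bigr).
\]
A term with $n_i\ne m+j_0$ is at least $cK$, with $c$ independent of small $\delta$. The other terms vanish, apart from errors that add up to $O(\delta K)$ for each exceptional exponent. So the sum is at least $cK/2$ unless $w$ is a power of $\alpha$. Hence $\Theta(t)=\arg\ell_\alpha(t)$, and all other words of this form, as well as the powers of $p$, have cost bounded away from zero. Thus $\A_t$ is the closed geodesic $\alpha$, a contradiction.
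\end{proof}

\section{Poles for Complex Deformations}\label{sec:poles}

We call $t\in\D^+$ \emph{generic} if $\Ima t>0$ and the following conditions hold.
\begin{enumerate}
\item[(G1)] $q_\gamma\notin\R$ whenever $\ell_\gamma$ is non-constant along the arc.
\item[(G2)] $\zeta_w\ne0$ and $b_w\ne0$ for all non-trivial words.
\item[(G3)] Distinct words from the source to the same state have distinct values $g_w(0)$.
\item[(G4)] Distinct left-infinite words $p_\gamma^\infty w$ that end at the same cusp have starting points with distinct values of $e(x)$ in that cusp.
\end{enumerate}
Conditions (G2)--(G4) hold for real $t$. So the non-generic points lie on countably many analytic curves.

\begin{prop}\label{prop:poles}
Let $t$ be generic, and suppose that $\A_t$ is periodic. Then there are finitely many modes $(\nu,b)$ such that the functions $F_{\nu,b}(\cdot,t)$ together have at least $cr^2$ poles in $|s|\le r$ for all large $r$.
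\end{prop}

We fix such a $t$ for the rest of this section. From now on $\gamma$ ranges over the oriented primitive closed geodesics of $\A_t$. They all satisfy $\ell_\gamma=e^{i\Theta}|\ell_\gamma|$. We write
\[
s=-\mu+i\xi e^{-i\Theta}\quad(\mu,\xi\in\R),\qquad \cc(w)=\Rea\bigl(ie^{-i\Theta}\sigma_w\bigr).
\]
Thus $|e^{-s\sigma_w}|=e^{-\xi\cc(w)+\mu\Rea\sigma_w}$, and $\cc(p_\gamma)=0$. Take $M$ so large that a stretch of letters not counted by $D=D_M$ follows a single $\gamma$. Lemma~\ref{lem:coercive} gives
\begin{equation}\label{eq:coercive}
\cc(w)\ge cD(w)-C.
\end{equation}

\subsection{Optimal Words}
Let $\en_\gamma$ be the infimum of $\cc$ over the initial words ending at $\gamma$, and let $\ex_\gamma$ be the infimum over the final words beginning at $\gamma$. Call a word \emph{optimal} if it attains its infimum.

\begin{lemma}\label{lem:optimal}
Up to trailing powers of $p_\gamma$ there are finitely many optimal initial words, and up to leading powers there are finitely many optimal final words. There is $\eta>0$ such that all other initial and final words exceed their infimum by at least $\eta$. Every non-trivial connecting word $u$ from $\gamma$ to $\gamma'$ satisfies
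\begin{equation}\label{eq:strict}
\en_\gamma+\cc(u)\ge\en_{\gamma'}+\eta .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that there are infinitely many initial words, not ending in $p_\gamma$, whose values of $\cc$ tend to $\en_\gamma$. By \eqref{eq:coercive}, a subsequence has the form $u_0p_1^{n_1}u_1\cdots p_r^{n_r}u_r$. Here $r\ge1$, the words $u_i$ are fixed and non-trivial, each $p_i$ is one of the $p_\gamma$, and all $n_i\to\infty$. By \eqref{eq:wind}, $\sum\cc(u_i)=\en_\gamma$.

Now keep $n_1=n$ fixed and let the other exponents tend to infinity. Then $\cc$ tends to
\[
\en_\gamma+2\Rea\bigl(ie^{-i\Theta}\log(1-q_1^n\zeta_{u_0}b_{u_1})\bigr).
\]
By (G1) and (G2) the last term is negative for suitable large $n$. This contradicts the definition of $\en_\gamma$, and proves the statements on initial words. Final words are treated in the same way.

For \eqref{eq:strict}, let $w$ be an optimal initial word for $\gamma$. The words $wp_\gamma^nu$ are not optimal for large $n$, and their values of $\cc$ tend to $\en_\gamma+\cc(u)$.
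\end{proof}

\subsection{Continuation of the Dirichlet Series}
Let $\phi_{e'}(z)\in V^*$ be a finite linear combination of the functions $e(-\nu(x_{e'}\pm z))(\cdot,b)_V$ in \eqref{eq:fourier}, with coefficients depending only on the cusp at which $e'$ ends. Put
\[
F(s)=\sum_wL_w^{-2s}\phi_{e'}(g_w(0))\,U_wv_e .
\]
By \eqref{eq:dist} and \eqref{eq:coercive} this converges absolutely for $\xi\ge0$ and $\mu\le-C$. There it is a linear combination of the $F_{\nu,b}/\beta_\nu$. Let $\cc_*=\min_\gamma(\en_\gamma+\ex_\gamma)$.

Let $N$ be large. Say that a position in a word is \emph{marked by $\gamma$} if it is preceded by $p_\gamma^N$. The words $p_\gamma$ are primitive and pairwise non-conjugate, so long powers of them overlap only boundedly unless they are equal and aligned. Cut each word at its marks. If it has any, we obtain:
\begin{itemize}
\item an initial word;
\item connecting words, each of which is either $p_\gamma$ or is non-trivial and ends with $p_{\gamma'}^{N-C}$;
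\item a final word.
\end{itemize}
Which pieces may follow a mark depends only on its label $\gamma$.

Let $\mathcal H$ be the direct sum over $\gamma$ of the $V^*$-valued Hardy spaces of the disc $|\zeta|<\rho$. Given $\rho$, take $N$ so large that the connecting pieces map this disc into $|\zeta|<\rho/2$, and that the initial pieces have $|\zeta_w|<\rho/2$. Define
\begin{align*}
(\mathsf Df)_\gamma(\zeta)&=e^{-s\ell_\gamma}f_\gamma(q_\gamma\zeta)U_{p_\gamma},&
(\mathsf Kf)_\gamma(\zeta)&=\sum_{w}e^{-s\sigma_w(\zeta)}f_{\gamma'}(\tilde g_w(\zeta))U_w,\\
\mathsf I f&=\sum_we^{-s\sigma_w}f_\gamma(\zeta_w)U_wv_e,&
\mathsf f_\gamma(\zeta)&=\sum_we^{-s\sigma_w(\zeta)}\phi_{e'}(g_w(z))U_w .
\end{align*}
The sums run over the non-trivial connecting pieces, the initial pieces and the final pieces, respectively. If $F_0$ is the sum over the words without marks, then
\begin{equation}\label{eq:renewal}
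F=F_0+\mathsf I\,(1-\mathsf D-\mathsf K)^{-1}\mathsf f .
\end{equation}

Each piece, and each word without marks, has length $|\sigma_w|\le CN(1+D(w))$, and there are at most $(CN)^{C(d+1)}$ of them with $D(w)\le d$. Also $|\sigma_w(\zeta)-\sigma_w|\le C\rho$. Fix $\delta=\eta/10$, and choose first $\rho$, then $N$, and then $\epsilon$ small. By \eqref{eq:coercive}, all these series converge to holomorphic functions in the region
\begin{equation}\label{eq:region}
|\mu|\le2\epsilon\xi,\qquad \xi\ge\xi_0(\epsilon).
\end{equation}
In that region, by Lemma~\ref{lem:optimal},
\begin{equation}\label{eq:norms}
\|\mathsf I_\gamma\|\le e^{-\xi(\en_\gamma-\delta)},\quad
\|\mathsf f_\gamma\|\le e^{-\xi(\ex_\gamma-\delta)},\quad
\|\mathsf K_{\gamma\gamma'}\|\le e^{-\xi(\en_{\gamma'}-\en_\gamma+\eta-\delta)} .
\end{equation}
The non-optimal words contribute to $\mathsf I_\gamma$ and $\mathsf f_\gamma$ with an additional factor $e^{-\eta\xi}$. So \eqref{eq:renewal} continues $F$ meromorphically to \eqref{eq:region}. For small $\epsilon$ and large $\xi_0$ this region lies in $\Rea s>1$.

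The operator $\mathsf D$ is diagonal in the monomials $\zeta^m$. The poles of $(1-\mathsf D)^{-1}$ are the points
\begin{equation}\label{eq:lattice}
\mu=m\in\Z_{\ge0},\qquad \xi=(\vartheta+2\pi j)/|\ell_\gamma|,\quad j\in\Z,
\end{equation}
where $e^{i\vartheta}$ is an eigenvalue of $U_{p_\gamma}$. At distance at least $c$ from them, $(1-\mathsf D)^{-1}$ is bounded. Expanding in powers of $\mathsf K$ and using \eqref{eq:norms}, we find at such points
\begin{equation}\label{eq:main}
F=F_0+\mathsf I\,(1-\mathsf D)^{-1}\mathsf f+O\bigl(e^{-\xi(\cc_*+\eta/2)}\bigr).
\end{equation}

\subsection{The Residues}

\begin{proof}[Proof of Proposition~\ref{prop:poles}]
Put $B_w=e^{\sigma_w}\zeta_w$ for initial words and $B_{w'}=e^{\sigma_{w'}}b_{w'}$ for final words. Consider the finitely many triples $(\gamma,w,w')$ in which $\en_\gamma+\ex_\gamma=\cc_*$, and $w$ and $w'$ are optimal initial and final pieces. Let $(\gamma_*,w_*,w_*')$ maximize $|B_wB_{w'}|$, and call the maximum $B_*$. It is positive by (G2).

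Choose a spectral projection $\Pi$ of $U_{p_{\gamma_*}}$, with eigenvalue $e^{i\vartheta}$, such that $\Pi U_{w_*}v_e\ne0$. Choose $\psi\in V^*$ with $\psi U_{w'_*}\Pi U_{w_*}v_e\ne0$. By (G4) and polynomial interpolation, we can choose $\phi$ so that $\phi_{e'}(g_{w'}(z_{p_\gamma}))$ equals $\psi$ for $(\gamma,w')=(\gamma_*,w_*')$ and vanishes for the other optimal final pieces. None of these choices depends on $\epsilon$.

Let $T$ be large. Consider the poles \eqref{eq:lattice} belonging to $(\gamma_*,\vartheta)$ with $\epsilon T/2\le m\le\epsilon T$ and $T\le\xi\le2T$. Surround each by a small circle that keeps a distance $c$ from all points \eqref{eq:lattice}. We can make these circles disjoint, and such that they enclose only points with the same $m$, and no further point belonging to $\gamma_*$. We estimate the integral of $F$ over such a circle by \eqref{eq:main}.

Write $(x)_m=x(x+1)\cdots(x+m-1)$. Let $\Psi=\sum\Psi_k\zeta^k$ be holomorphic near $0$, and let $b\ne0$ be fixed. The coefficient of $\zeta^m$ in $(1-b\zeta)^{-2s}\Psi(\zeta)$ is
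\[
\frac{(2s)_m}{m!}\,b^m\sum_{k\le m}\Psi_kb^{-k}\prod_{l<k}\frac{m-l}{2s+m-1-l}
=\frac{(2s)_m}{m!}\,b^m\bigl(\Psi_0+O(\epsilon)\bigr).
\]
At a pole \eqref{eq:lattice}, a triple $(\gamma,w,w')$ therefore contributes to the residue a term of size
\[
O\Bigl(\tfrac{|(2s)_m|}{m!}\,e^{-\xi\cc_*}|B_wB_{w'}|^m\bigl(|\phi_{e'}(g_{w'}(z_{p_\gamma}))|+\epsilon\bigr)\Bigr).
\]
Put $\mathcal M=|(2s)_m|\,e^{-\xi\cc_*}B_*^m/m!$, which varies by a bounded factor inside the circle. Since $|(2s)_m|\ge m!$, we have $\mathcal M\ge e^{-\xi(\cc_*+C\epsilon)}$. So for small $\epsilon$ the error in \eqref{eq:main}, and the contribution of all pairs of pieces outside our finite set of triples, are $o(\mathcal M)$. The integral thus has modulus
\begin{equation}\label{eq:integral}
\frac{2\pi\mathcal M}{|\ell_{\gamma_*}|}\Bigl(\,\Bigl|\sum_w A_w\,\frac{B_w^m}{|B_{w_*}|^m}\,\frac{Y_w^j}{|Y_{w_*}|^j}\Bigr|+O(\epsilon)+o(1)\Bigr),
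\qquad Y_w=e^{-2\pi i\sigma_w/\ell_{\gamma_*}}.
\end{equation}
Here $w$ runs over the optimal initial pieces for $\gamma_*$ with $|B_w|=|B_{w_*}|$. The number $A_w$ is a fixed non-zero multiple of $\psi U_{w_*'}\Pi U_wv_e$, so $A_{w_*}\ne0$. All the $Y_w$ have the same modulus, because $\cc(w)=\en_{\gamma_*}$.

The pairs $(B_w,Y_w)$ are distinct. Indeed, if those of $w$ and $\tilde w$ agree, then $\sigma_w-\sigma_{\tilde w}=n\ell_{\gamma_*}$ and $\zeta_w=q_{\gamma_*}^n\zeta_{\tilde w}$ for an integer $n$, which we may take to be non-negative. By (G3), $w=\tilde wp_{\gamma_*}^n$. Both words end at their first mark, so $n=0$.

The sum in \eqref{eq:integral} is therefore a non-trivial combination of distinct unitary characters of $(m,j)\in\Z^2$. It is bounded, and its mean square over large rectangles tends to $\sum|A_w|^2$. So it is at least $c$ for a positive proportion of our pairs $(m,j)$, with $c$ independent of $\epsilon$. We now fix $\epsilon$ small enough. Then $F$ has a pole inside at least $c\epsilon T^2$ of the circles. The $\beta_\nu$ have no zeros there, so each of these is a pole of one of the $F_{\nu,b}$ that make up $F$.
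\end{proof}

\section{Resonance Counting}\label{sec:count}

\subsection{From Real to Complex Parameters}

\begin{prop}\label{prop:lelong}
Suppose that the arc lies in $\W$. Then for every mode $(\nu,b)$ and every $t\in\D$ with $\Ima t>0$, the function $F_{\nu,b}(\cdot,t)$ has $o(r^2)$ poles in $|s|\le r$.
\end{prop}

\begin{proof}
Put $z=s-2$. The form $m_t$ factors through the embedding $\iota\colon H\to L^2$, whose singular values are $O(j^{-1/2})$, and $\tr$ has finite rank. So
\[
P_t(2)^{-1}P_t(s)=1+zB+z^2K_1K_2 ,
\]
where $B$, $K_1$ and $K_2=\iota$ have singular values $O(j^{-1/2})$, uniformly in $t\in\D$. The inverse of this operator is the upper left block of $(1+z\mathbf A)^{-1}$, where
\[
\mathbf A=\begin{pmatrix}B&K_1\\-K_2&0\end{pmatrix}.
\]
By Weyl's multiplicative inequality the eigenvalues of $\mathbf A$ are $O(j^{-1/2})$. Hence $F_{\nu,b}(\cdot,t)$ has at most $Cr^2$ poles in $|z|\le r$, counted with order, uniformly in $t$.

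For real $t$ we may restrict everything to $H'$, since $\tr$ vanishes on cusp forms. There the singular values are $o(j^{-1/2})$, because $X_t\in\W$. So for real $t$ the number of poles is $o(r^2)$.

Let $G$ be a holomorphic function on $\C\times\D$ whose divisor is the polar divisor of $F_{\nu,b}$, normalized by $G(2,t)=1$. Every pole of $F_{\nu,b}(\cdot,t)$ is a zero of $G(\cdot,t)$. Outside a countable set of $t$ the poles and the zeros agree, with multiplicities. The function
\[
n(z,t)=\frac1{2\pi}\int_0^{2\pi}\log\bigl|G(2+ze^{i\varphi},t)\bigr|\,d\varphi
\]
is continuous and plurisubharmonic, and it increases with $|z|$. By Jensen's formula, $n(z,t)\le C|z|^2$ everywhere, and $n(z,t)=o(|z|^2)$ for all but countably many real $t$.

The set $\{n<k\}$ is a pseudoconvex Hartogs domain $\{|z|<\varrho_k(t)\}$. Therefore $u_k=\frac12\log k-\log\varrho_k$ is subharmonic on $\D$, or identically $-\infty$. The functions $u_k$ are uniformly bounded above, and they tend to $-\infty$ almost everywhere on $\D\cap\R$ as $k\to\infty$. This diameter has positive harmonic measure in the upper half-disc. So Fatou's lemma gives $u_k(t)\to-\infty$ whenever $\Ima t>0$. This means that $n(z,t)=o(|z|^2)$, and the claim follows from Jensen's formula.
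\end{proof}

\begin{cor}\label{cor:key}
If an arc lies in $\W$, then $\A_t$ is not periodic for any $t\in\D^+$.
\end{cor}

\begin{proof}
Otherwise $\A_t$ would be periodic for a generic $t$, by Lemma~\ref{lem:usc}. Propositions~\ref{prop:poles} and~\ref{prop:lelong} would then contradict each other.
\end{proof}

\subsection{The Endgame}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Let an arc meet $\W$ in an uncountable set. By Lemma~\ref{lem:persist} it lies in $\W$. By Proposition~\ref{prop:constant}, each subarc contains one on which $\A_t$ is a constant compact lamination. By Corollary~\ref{cor:key} this lamination has a non-closed leaf, since a compact lamination with only closed leaves has finitely many. So we have a stretch arc. Repeating the argument on it with $t$ replaced by $-t$ gives a stretch arc for both orientations.

It remains to show that none of the balls in Lemma~\ref{lem:persist}(2) has full dimension. If one did, Lemma~\ref{lem:persist}(1) would give $\W=\T$. So it suffices to find one arc on which some $\A_t$ is periodic.

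Choose Fenchel--Nielsen coordinates, and give one of the pants curves $\gamma$ the length $\ell=\ell_0e^t$, with $\ell_0$ small. Keep the other lengths fixed and all twists zero. A collar of $\gamma$ carries the metric
\[
\mathsf g=\frac{du^2}{u^2+\ell^2}+(u^2+\ell^2)\,dx^2,\qquad |u|\le1,\quad x\in\R/\Z .
\]
The complement of the collar depends smoothly on $\ell^2$ up to $\ell=0$, because the sides of the right-angled hexagons depend analytically on $\cosh(\ell/2)$. Hence $\frac12\dot{\mathsf g}\le\ell^2(u^2+\ell^2)^{-1}\mathsf g$ in the collar, and $\dot{\mathsf g}=O(\ell^2)\,\mathsf g$ outside it.

It follows that $\theta=1$. Every closed geodesic other than a multiple of $\gamma$ leaves the collar, so it satisfies $\ell_\alpha-\dot\ell_\alpha\ge c$. Thus $\A_t=\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:countable}]
If $\W$ is uncountable, it contains an arc by Lemma~\ref{lem:persist}. By Proposition~\ref{prop:constant} we may assume that $\A_t$ is constant for real $t$. For the once-punctured torus, Proposition~\ref{prop:torus} now contradicts Corollary~\ref{cor:key}.

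Once-punctured tori and four-punctured spheres are finite covers of the orbifolds of signature $(0;2,2,2,\infty)$, and this identifies the three Teichm\"uller spaces analytically. In a fixed finite cover, a closed geodesic lifts with bounded degree, and its cost is multiplied by this degree. So the periodicity of $\A_t$ is unaffected by passing to a common finite cover. Proposition~\ref{prop:torus} therefore applies to four-punctured spheres as well.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:covers}]
There are countably many finite covers of $S$. The cusp forms on such a cover are the cusp forms on $X$ twisted by the associated permutation representation, which is singular. Now apply Theorems~\ref{thm:countable} and~\ref{thm:structure}.
\end{proof}

\end{document}
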